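# Error terms for counting in Anosov representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be a projective Anosov representation of a non-elementary hyperbolic group. We show that the number of elements with $\|\rho(\gamma)\|\le R$ is $cR^h+O(R^{h-\varepsilon})$, for any norm and with no irreducibility assumption. Power savings also hold for the Cartan and Jordan projections of every Anosov representation, measured by any linear form positive on the limit cone. For Zariski dense Borel Anosov representations we give a complete asymptotic expansion of the orbit count in Riemannian balls. In higher rank its second term is generically non-zero.

## 1. Introduction

Let $\Gamma$ be a non-elementary word hyperbolic group, with word length $|\cdot|$ and boundary $\partial\Gamma$. Give $\overline\Gamma=\Gamma\cup\partial\Gamma$ a visual metric. We study the error terms in the counting theorems of Sambarino [S1]. Elements of $\mathrm{PGL}(d,\mathbb R)$ are represented by matrices of determinant $\pm1$, with singular values $\sigma_1\ge\sigma_2\ge\cdots$.

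**Definition.** A representation $\rho:\Gamma\to\mathrm{PGL}(d,\mathbb R)$ is *projective Anosov* if $\sigma_2(\rho\gamma)/\sigma_1(\rho\gamma)\le Ce^{-c|\gamma|}$ for some $c,C>0$ and all $\gamma$.

The strictly convex representations of [S1] are projective Anosov [GW]. Thus the class contains Hitchin representations and groups dividing a strictly convex set. It also contains reducible representations, and representations of free groups and of groups with torsion.

For strictly convex representations and operator norms, Sambarino proved that $\#\{\gamma:\|\rho(\gamma)\|\le R\}\sim cR^h$. We obtain a power saving.

**Corollary (of Theorem A).** *Let $\rho$ be projective Anosov and let $\|\cdot\|$ be any norm on $d\times d$ matrices. There exist $h,c,\varepsilon>0$ such that*
$$\#\{\gamma\in\Gamma:\|\rho(\gamma)\|\le R\}=cR^h+O(R^{h-\varepsilon}).$$

This is the case $F=1$ of an equidistribution theorem. We write $\gamma_+$ and $\gamma_-$ for the attracting and repelling points of $\gamma$.

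**Theorem A.** *With the same hypotheses, there exist $h,c>0$ and a probability $m_0$ on $\partial\Gamma\times\partial\Gamma$ with the following property. For every $\nu\in(0,1]$ there is $\varepsilon>0$ such that, for $F\in C^\nu(\overline\Gamma\times\overline\Gamma)$,*
$$\sum_{\log\|\rho(\gamma)\|\le t}F(\gamma^{-1},\gamma)=ce^{ht}\int F\,dm_0+O\big(\|F\|_{C^\nu}\,e^{(h-\varepsilon)t}\big).$$
*For an operator norm $m_0$ is a product measure. If $\Gamma$ is torsion free, $(\gamma^{-1},\gamma)$ may be replaced by $(\gamma_-,\gamma_+)$, for $\gamma\ne e$.*

Now let $G$ be a connected semisimple real algebraic group, with Cartan projection $a$ and Jordan projection $\lambda$. Let $\Theta$ be a non-empty set of simple roots. A representation $\rho:\Gamma\to G$ is *$\Theta$-Anosov* if $\alpha(a(\rho\gamma))\ge c|\gamma|-C$ for all $\alpha\in\Theta$. It is *Borel Anosov* if this holds for all simple roots.

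Let $\mathfrak a_\Theta^*$ be the span of the fundamental weights attached to $\Theta$. Call $\varphi\in\mathfrak a_\Theta^*$ *positive* if $\varphi(a(\rho\gamma))\ge c|\gamma|-C$. Equivalently, $\varphi$ is strictly positive on the limit cone minus the origin.

**Theorem B.** *Let $\rho$ be $\Theta$-Anosov and let $\varphi\in\mathfrak a_\Theta^*$ be positive. There exist $h,c,\varepsilon>0$ such that:*

1. $\#\{\gamma:\varphi(a(\rho\gamma))\le t\}=ce^{ht}+O(e^{(h-\varepsilon)t})$.

*If $\Gamma$ is torsion free, then moreover:*

2. $\#\{[\gamma]\text{ primitive}:\varphi(\lambda(\rho\gamma))\le t\}=\mathrm{Li}(e^{ht})+O(e^{(h-\varepsilon)t})$.
3. *The translation flow of $\varphi$ mixes exponentially, for its Bowen–Margulis measure and Hölder observables.*

Zariski density is not assumed. It is natural to expect the same error term for Riemannian balls in the symmetric space $X$ of $G$. This turns out to be false. Let $o\in X$ be the base point and put $N_p(t)=\#\{\gamma:d_X(p,\rho(\gamma)o)\le t\}$.

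**Theorem C.** *Let $\rho$ be Borel Anosov and Zariski dense. There exist $h>0$ and real analytic functions $c_0>0,c_1,c_2,\dots$ on $X$ such that, for all $p$ and $n$,*
$$N_p(t)=e^{ht}\Big(c_0(p)+\frac{c_1(p)}t+\dots+\frac{c_n(p)}{t^n}+O(t^{-n-1})\Big).$$
*If $G$ has real rank at least two, $c_1$ is not identically zero. So for almost every $p$ the relative error in $N_p(t)\sim c_0(p)e^{ht}$ has exact order $1/t$.*

Theorem C comes from a formula with a power-saving error for Cartan projections in arbitrary convex sets (Corollary 5.7). We give no numerical value for any of the exponents $\varepsilon$.

For Zariski dense groups, item 2 of Theorem B is due to Chow–Sarkar [CS], who also prove item 3 outside an exceptional cone of forms. For irreducible projective Anosov representations, items 2 and 3 are due to Delarue–Monclair–Sanders [DMS], after Pollicott–Sharp [PS] proved item 2 for certain surface groups. What is new in these two items is the removal of those restrictions. We know of no earlier power saving, for general Anosov groups in higher rank, in Theorem A or in item 1.

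Guedes Bonthonneau–Lefeuvre–Weich [GLW] continue the Poincaré series meromorphically. Under a Diophantine condition they also expand the correlations of the diagonal flow in inverse powers of time. Corollary 6.2 removes that condition. The leading term in Theorem C is due to Sambarino [S2]. Edwards–Lee–Oh [ELO] obtain a relative error $O(t^{-\eta})$ for some $\eta>0$, for a wider class of groups, assuming local mixing at a polynomial rate.

### Method and techniques

We prove an estimate of Dolgopyat type [Do] for the vector valued Busemann cocycle, uniformly in the direction of the frequency. The usual approach requires a non-concentration property of the limit set, which Chow and Sarkar point out fails in higher rank.

We work instead with the functions $x\mapsto\omega([y,x]-[y',x])$, where $[\cdot,\cdot]$ is the Gromov product of the representation and $\omega$ is a frequency. This family is $\Gamma$-invariant, and the differentials of its members are rational of bounded degree. These two facts give a Remez-type inequality at all scales (§3).

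That inequality is enough to run the induction on scales of Dyatlov–Jin [DJ] and Backus–Leng–Tao [BLT], provided scales are measured by the cross ratio itself (§4). The passage from such a bilinear estimate to transfer operators is in the spirit of Dyatlov–Zworski [DZ]. For random walks on split groups, an analogous spectral gap was proved by Li [Li] using sum-product estimates.

Section 2 sets up the cocycles. In §5 we study the Poincaré series, with a Markov chain on $\overline\Gamma$ in place of a symbolic coding. Theorems A and B are proved in §6 and Theorem C in §7.

## 2. Cocycles and Patterson–Sullivan measures

The letters $c,C$ denote positive constants that may change from line to line. We use the basic theory of hyperbolic groups [GH]. Write $(x|y)_p$ for the Gromov product of the word metric, and $(x|y)=(x|y)_e$. Identities involving Gromov products of boundary points hold up to a bounded error.

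Fix a small $\kappa>0$ and a metric on $\overline\Gamma$ with $d(x,y)\asymp e^{-\kappa(x|y)}$ for $x\ne y$. Balls $B(x,r)$ are taken in $\partial\Gamma$. The identity
$$(\gamma x|\gamma x')=|\gamma|+(x|x')-(\gamma^{-1}|x)-(\gamma^{-1}|x')$$
has two consequences. First, if $(\gamma^{-1}|x)$ and $(\gamma^{-1}|x')$ are at most $R$, then
$$d(\gamma x,\gamma x')\le C_Re^{-\kappa|\gamma|}d(x,x'),\qquad d(\gamma x,\gamma)\le C_Re^{-\kappa|\gamma|}.\tag{2.1}$$
Second, if $\gamma$ lies on a geodesic ray from $e$ to $x\in\partial\Gamma$, and $x'\in B(x,e^{-\kappa|\gamma|})$, then for all $y\in\partial\Gamma$
$$d(\gamma^{-1}x',\gamma^{-1}y)\asymp\min\{1,\ e^{\kappa|\gamma|}d(x',y)\}.\tag{2.2}$$

If $\gamma$ has infinite order, then $|\gamma^n|\ge|\gamma^{n-1}|$ for infinitely many $n$. For these $n$ we have $(\gamma|\gamma^n)\ge|\gamma|/2$. Hence
$$d(\gamma,\gamma_+)\le Ce^{-\kappa|\gamma|/2}.\tag{2.3}$$
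Recall also that the pairs $(\gamma_-,\gamma_+)$ are dense in $\partial\Gamma\times\partial\Gamma$. So every point of this product is a limit of pairs $(\gamma_n^{-1},\gamma_n)$.

**Remark 2.1.** For a function $F$ on $\overline\Gamma\times\overline\Gamma$ we write $F(\gamma)=F(\gamma^{-1},\gamma)$. The point $(\gamma^{-1},\gamma)$ is at distance at least $ce^{-\kappa|\gamma|}$ from every other point. So if $F$ is Hölder, any function $\gamma\mapsto F(\gamma)+O(e^{-c|\gamma|})$ also comes from a Hölder function, with the same values on $\partial\Gamma\times\partial\Gamma$.

Let $\rho$ be projective Anosov on a Euclidean space $V$. There are Hölder maps $\xi:\overline\Gamma\to\mathbb P(V)$ and $\eta:\overline\Gamma\to\mathbb P(V^*)$ with the following properties [BPS, GGKW].

- They are equivariant on $\partial\Gamma$, and $\xi(x)\not\subset\ker\eta(y)$ for distinct $x,y\in\partial\Gamma$.
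- If $\gamma$ has infinite order, $\rho\gamma$ is proximal with attracting line $\xi(\gamma_+)$ and repelling hyperplane $\ker\eta(\gamma_-)$.
- For unit vectors $v\in\xi(\gamma)$ and $\theta\in\eta(\gamma^{-1})$,
$$\rho(\gamma)/\|\rho(\gamma)\|=\pm v\otimes\theta+O(e^{-c|\gamma|}).\tag{2.4}$$

On $\Gamma$ these maps are the top singular directions. They move by $O(e^{-c|\gamma|})$ along an edge at $\gamma$ of the Cayley graph, and summing along geodesics gives their Hölder continuity on $\overline\Gamma$.

We treat all our theorems at once. Fix finitely many projective Anosov representations $\rho_i$ on Euclidean spaces $V_i$, and vectors $\mathbf e_i$ in a real vector space $\mathfrak a$ of dimension $k$. Put
$$a(\gamma)=\sum_i\log\|\rho_i\gamma\|\,\mathbf e_i,\qquad\lambda(\gamma)=\lim_n a(\gamma^n)/n,$$
where the norms are Euclidean operator norms. For $x,y\in\Gamma$ set
$$[y,x]=a(y^{-1}x)-a(y^{-1})-a(x).$$

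**Lemma 2.2.** *The function $[\cdot,\cdot]$ extends to the complement of the diagonal of $\partial\Gamma$ in $\overline\Gamma\times\overline\Gamma$. The extension is bounded and Hölder on each set $\{(y|x)\le R\}$, with an exponent independent of $R$. For distinct boundary points,*
$$[y,x]=\sum_i\log|\theta_i(v_i)|\,\mathbf e_i,$$
*where $\theta_i\in\eta_i(y)$ and $v_i\in\xi_i(x)$ are unit vectors.*

*Proof.* It suffices to treat one representation. Take polar decompositions $\rho(x)=\|\rho x\|P(x)K$ and $\rho(y^{-1})=\|\rho y^{-1}\|K'P^*(y)$, with $K,K'$ orthogonal. By (2.4), $P$ and $P^*$ extend to Hölder maps on $\overline\Gamma$. On the boundary they are the orthogonal projections onto $\xi(x)$ and $(\ker\eta(y))^\perp$. We have $[y,x]=\log\|P^*(y)P(x)\|$. This product is non-zero if $x$ or $y$ lies in $\Gamma$, and by transversality if they are distinct boundary points. Compactness concludes. ∎

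Define $\beta(g,x)=a(g)+[g^{-1},x]$ and $\overline\beta(g,y)=a(g^{-1})+[y,g^{-1}]$. For $x\in\Gamma$ we have $\beta(g,x)=a(gx)-a(x)$. By continuity $\beta$ and $\overline\beta$ are cocycles on $\overline\Gamma$, and
$$[gy,gx]=[y,x]-\overline\beta(g,y)-\beta(g,x).\tag{2.5}$$
Also $\beta(\gamma,\gamma_+)=\lambda(\gamma)$. Replacing each $\rho_i$ by its contragredient replaces $a(\gamma)$ by $a(\gamma^{-1})$ and $[y,x]$ by $[x,y]$. We refer to this as *symmetry*.

**Definition.** A form $\varphi\in\mathfrak a^*$ is *positive* if $\varphi(a(\gamma))\ge c|\gamma|-C$. The function $a$ is *non-degenerate* if there is no $\omega\in\mathfrak a^*\setminus\{0\}$ for which $\omega\circ\lambda:\Gamma\to\mathbb R$ is a homomorphism.

**Example 2.3.** If $k=1$ and a positive form $\varphi$ exists, then $a$ is non-degenerate. Indeed $\varphi\lambda(\gamma)$ and $\varphi\lambda(\gamma^{-1})$ are both positive when $\gamma$ has infinite order.

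**Example 2.4.** For each simple root $\alpha$ of $G$, Tits [Ti] provides a representation $\pi_\alpha$ whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight. For a suitable Euclidean norm, $\log\sigma_1(\pi_\alpha g)=\chi_\alpha(a(g))$ and $\log(\sigma_1/\sigma_2)(\pi_\alpha g)=\alpha(a(g))$.

If $\rho$ is $\Theta$-Anosov, the $\pi_\alpha\rho$ with $\alpha\in\Theta$ are therefore projective Anosov. So $\varphi(a(\rho\gamma))$ has the above form for every $\varphi\in\mathfrak a_\Theta^*$. So does the image of $a(\rho\gamma)$ in the dual $\mathfrak a_\Theta$ of $\mathfrak a_\Theta^*$.

If $\rho$ is Zariski dense, this last function is non-degenerate. Indeed a homomorphism to $\mathbb R$ vanishes on $[\Gamma,\Gamma]$, whose image is Zariski dense. By Benoist [Be], the Jordan projections of a Zariski dense subgroup span the Cartan subspace.

*From now on $a$ is non-degenerate and $\varphi$ is a positive form.* Put $\ell=\varphi\circ a$. The critical exponent of $\sum e^{-s\ell(\gamma)}$ is positive and finite, and we rescale $\varphi$ to make it $1$. Patterson's construction gives probabilities $\mu,\overline\mu$ on $\partial\Gamma$ with
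$$\mu(gE)=\int_Ee^{-\varphi\beta(g,x)}d\mu(x),\qquad\overline\mu(gE)=\int_Ee^{-\varphi\overline\beta(g,y)}d\overline\mu(y).$$
They have full support, by minimality. We need Sullivan's shadow lemma in the following form.

**Lemma 2.5.** *The measures $\mu,\overline\mu$ are doubling. There are balls $O_\gamma\subset\partial\Gamma$, all of whose points are within $Ce^{-\kappa|\gamma|}$ of $\gamma$, such that*
$$\mu(O_\gamma)\asymp e^{-\ell(\gamma)},\qquad\overline\mu(O_\gamma)\asymp e^{-\ell(\gamma^{-1})}.$$
*The $O_\gamma$ with $|\gamma|=n$ have bounded multiplicity, and $\sum_{|\gamma|=n}e^{-\ell(\gamma)}\asymp1$.*

*Proof.* Let $\gamma$ lie on a ray to $x$ and put $B=B(x,e^{-\kappa|\gamma|})$. By (2.2), $\gamma^{-1}B$ contains a ball of fixed radius. On $\gamma^{-1}B$ the function $(\gamma^{-1}|\cdot)$ is bounded, so $\beta(\gamma,\cdot)=a(\gamma)+O(1)$ there. Thus $\mu(B)\asymp e^{-\ell(\gamma)}$.

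Since $\ell$ changes by a bounded amount along an edge, $\mu$ is doubling. Every element of $\Gamma$ is at bounded distance from some ray, which gives the balls $O_\gamma$. For $|\gamma|=n$ they have bounded multiplicity, and their $C$-fold enlargements cover $\partial\Gamma$. This gives the last estimate. The statements for $\overline\mu$ follow by symmetry. ∎

## 3. Oscillation of the cross ratio

By (2.5), the cross ratio
$$\Box(y,y';x,x')=[y,x]-[y',x]-[y,x']+[y',x']$$
is $\Gamma$-invariant. For $\omega\in\mathfrak a^*$ and $y,y'\in\partial\Gamma$, we call
$$\phi(x)=\omega([y,x]-[y',x])=\sum_i\omega(\mathbf e_i)\log\big|\theta_i(v_i)/\theta_i'(v_i)\big|$$
a *phase with poles $y,y'$*. Up to an additive constant, $\phi\circ\gamma$ is a phase with poles $\gamma^{-1}y,\gamma^{-1}y'$.

Let $\xi=(\xi_i)$. Let $Z$ be the complex Zariski closure of $\xi(\partial\Gamma)$ in $\prod_i\mathbb P(V_i\otimes\mathbb C)$, and let $Z_{\rm reg}$ be its smooth locus.

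**Lemma 3.1.** *The variety $Z$ is irreducible and $\xi(\partial\Gamma)\subset Z_{\rm reg}$. Let $W\subset Z_{\rm reg}$ be open and connected, and let $O\subset\partial\Gamma$ be open and non-empty, with $\xi(O)\subset W$. A holomorphic function on $W$ that vanishes on $\xi(O)$ is zero.*

*Proof.* A finite index subgroup preserves each component of $Z$ and acts minimally on $\partial\Gamma$. So a component meeting $\xi(\partial\Gamma)$ contains it, and $Z$ is irreducible. The singular locus is a proper invariant subvariety, so by minimality it misses $\xi(\partial\Gamma)$.

Let $f$ vanish on $\xi(O)$, and choose $g$ with $g_+\in O$. Removing the repelling hyperplanes of the $\rho_i(g)$ leaves an affine space with origin $\xi(g_+)$. On it $g$ acts linearly, with spectral radius less than $1$. Extend $f$ holomorphically to a neighbourhood of the origin in this space.

Use coordinates that are generalized eigenvectors for $P\mapsto P\circ g$. Then every monomial is a generalized eigenvector. Group the monomials of the Taylor series of $f$ according to the modulus $r_0>r_1>\cdots$ of their eigenvalue. This gives $f=\sum f_j$, where each $f_j$ is a polynomial.

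Let $p=\xi(x)$ with $x\neq g_-$. Then $f(g^np)=0$ for large $n$. Suppose that $j$ is the first index for which the sequence $f_j(g^np)$, $n\ge0$, is not identically zero. Taylor's formula gives $f_j(g^np)=O(r^n)$ for some $r<r_j$. This is impossible for a non-zero exponential polynomial in $n$ all of whose bases have modulus $r_j$.

So every $f_j$ vanishes on $\xi(\partial\Gamma\setminus\{g_-\})$, which is Zariski dense in $Z$. Hence $f$ vanishes on $Z$ near $\xi(g_+)$, and so on $W$. ∎

For $X,Y\subset\partial\Gamma$ at positive distance from each other, put
$$\Delta_\omega(X,Y)=\sup\{|\omega\Box(y,y';x,x')|:x,x'\in X,\ y,y'\in Y\}.$$

**Lemma 3.2.** *If $X$ and $Y$ have non-empty interior, then $\omega\mapsto\Delta_\omega(X,Y)$ is a norm on $\mathfrak a^*$.*

*Proof.* We first show that a phase which is constant on a non-empty open set is constant off its poles. The formula $\sum\omega(\mathbf e_i)\log|\theta_i/\theta_i'|$ defines a real analytic function on $Z_{\rm reg}\setminus\bigcup\{\theta_i\theta_i'=0\}$. This manifold is connected because $Z$ is irreducible. Near a point of $\xi(\partial\Gamma)$, the function is the real part of a holomorphic function $\sum\omega(\mathbf e_i)\log(\pm\theta_i/\theta_i')$ which is real on real points. By Lemma 3.1 it is constant on an open set, hence everywhere.

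Now suppose $\Delta_\omega(X,Y)=0$. Applying the above in $x$, and then by symmetry in $y$, gives $\omega\Box\equiv0$. So $\omega([y,x]-[y,x'])$ does not depend on $y$, and it has the form $u(x)-u(x')$.

By (2.5), $\omega\beta(g,x)+u(gx)-u(x)$ does not depend on $x$. It is therefore a homomorphism in $g$. It equals $\omega\lambda(g)$: evaluate at $g_+$ if $g$ has infinite order, and note that both vanish otherwise. Non-degeneracy gives $\omega=0$. ∎

The next inequality is the main geometric input. Its constants do not depend on $\omega$. Let $\nu$ be a Hölder exponent of $\xi$.

**Proposition 3.3.** *For every $r_1>0$ there is $r_0>0$ such that, for every $s\in(0,1]$, there is $C_s$ with the following property. Let $x\in\partial\Gamma$ and $r\le r_0$, and let $\phi$ be a phase with poles outside $B(x,r_1)$. Then for all $x_1,x_2,x'\in B(x,r)$,*
$$|\phi(x_1)-\phi(x_2)|\le C_s\Big(\frac{d(x_1,x_2)}r\Big)^{\nu}\operatorname{osc}_{B(x',sr)}\phi .$$

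*Proof. A fixed scale.* Fix $r_2>0$ and $x_0\in\partial\Gamma$, and consider the phases with poles outside $B(x_0,r_2/2)$. Use affine coordinates centred at $\xi(x_0)$. Choose the signs of $\theta_i,\theta_i'$ so that they are positive at this point. By transversality and compactness, there is a closed coordinate ball $\overline W\subset Z_{\rm reg}$ around $\xi(x_0)$ on which $\operatorname{Re}\theta_i,\operatorname{Re}\theta_i'\ge c$ for all these phases.

Let $O\subset B(x_0,r_2/2)$ be a neighbourhood of $x_0$ with $\xi(O)\subset W$. On $O$ we have $\phi=\Phi\circ\xi$, where
$$\Phi=\sum_i\omega(\mathbf e_i)(\log\theta_i-\log\theta_i'),\qquad d\Phi=P/Q,\qquad Q=\prod_i\theta_i\theta_i' .$$
Here $|Q|\asymp1$ on $\overline W$. The form $P$ lies in a fixed finite dimensional space, namely the restrictions to $\overline W$ of polynomial 1-forms of bounded degree. Give this space the sup norm. The $\nu$-Hölder constant of $\phi$ on $O$ is at most $C\|P\|$.

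We claim that $\|P\|\le C_s\operatorname{osc}_{B(x',s)}\phi$ whenever $B(x',s)\subset O$. Otherwise, after scaling $\omega$, there is a sequence with $\|P_n\|=1$ and $\operatorname{osc}_{B(x_n',s)}\phi_n\to0$. Pass to a subsequence along which $P_n$, $Q_n$ and $x_n'$ converge, with $x_n'\to x'$. Then $\Phi_n-\Phi_n(\xi(x_0))$ converges uniformly to a non-constant holomorphic function on $W$. The limit is constant on $\xi(B(x',s/2))$, contradicting Lemma 3.1.

Cover $\partial\Gamma$ by finitely many such sets $O$. We obtain $r_3\in(0,1]$ such that the inequality of the proposition holds at the single scale $r=r_3$, for poles outside $B(x,r_2)$.

*All scales.* Assume $r_1\le1$, and let $C$ be the constant in (2.2). Take $r_2=r_1/C$ and $r_0=r_3/C$. Given $r\le r_0$, let $\gamma$ be the last point on a ray to $x$ with $Cre^{\kappa|\gamma|}\le r_3$. By (2.2):

- $\gamma^{-1}$ sends the poles outside $B(\gamma^{-1}x,r_2)$;
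- $\gamma^{-1}$ sends $B(x,r)$ into $B(\gamma^{-1}x,r_3)$, multiplying distances by a factor comparable to $r_3/r$;
- $\gamma^{-1}B(x',sr)$ contains $B(\gamma^{-1}x',csr_3)$.

Apply the first step to $\phi\circ\gamma$. ∎

## 4. A bilinear estimate

**Proposition 4.1.** *For every $r_1>0$ there are $C,\varepsilon_1>0$ with the following property. If $X,Y\subset\partial\Gamma$ are Borel sets at distance at least $r_1$, if $|f|,|g|\le1$, and if $\omega\neq0$, then*
$$\Big|\int_X\int_Ye^{i\omega[y,x]}f(x)g(y)\,d\overline\mu(y)\,d\mu(x)\Big|\le C|\omega|^{-\varepsilon_1}.$$

*Proof.* The space $\partial\Gamma$ is doubling. So it has nested finite Borel partitions into *cubes*, such that a cube of generation $n$ lies between two concentric balls of radii $c8^{-n}$ and $C8^{-n}$ [KRS]. Each child of a cube carries a fixed proportion of its mass, for both $\mu$ and $\overline\mu$.

We may assume that $X$ and $Y$ are cubes of a fixed large generation, at distance at least $r_1/2$. There are finitely many such pairs. Write $\Delta=\Delta_\omega$. By Lemma 3.2, $\Delta(X,Y)\ge c|\omega|$, and we may assume $\Delta(X,Y)>1$.

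Let $I'\subset I\subset X$ be cubes $n$ generations apart, and let $B\subset Y$. Proposition 3.3 gives $b\in(0,1)$ and $C$, independent of $\omega$, with
$$b^n\Delta(I,B)\le\Delta(I',B)\le C8^{-\nu n}\Delta(I,B).\tag{4.1}$$
By symmetry the same holds in the second variable.

In $Y$ we keep only every $n_0$-th generation, with $n_0$ large. For a child $J'$ of $J$ and any $A\subset X$ we then have
$$\delta\,\Delta(A,J)\le\Delta(A,J')\le\tfrac b{100}\Delta(A,J),\qquad\overline\mu(J')\ge q\,\overline\mu(J),\tag{4.2}$$
with constants $\delta,q\in(0,\frac1{100})$.

Let $N$ be the largest integer with $\delta^N\Delta(X,Y)>\delta$. Then $N\ge c\log\Delta(X,Y)$. Let $J\subset Y$ be a cube of depth at most $N$ below $Y$, so that $\Delta(X,J)>\delta$. Let $\mathcal P_J$ be the partition of $X$ into the maximal cubes $I$ with $\Delta(I,J)\le\delta$. By (4.1), these satisfy $\Delta(I,J)>b\delta$. Choose $y_J\in J$ and put
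$$F_J(x)=\frac1{\overline\mu(J)}\int_Je^{i\omega([y,x]-[y_J,x])}g(y)\,d\overline\mu(y).$$

By induction from depth $N$ up to depth $0$, we construct positive functions $E_J$, constant on the cubes of $\mathcal P_J$, such that:

- (i) $|F_J|\le E_J$;
- (ii) $|F_J(x)-F_J(x')|\le2\Delta(\{x,x'\},J)\,E_J(x)$ when $x,x'$ lie in one cube of $\mathcal P_J$;
- (iii) $\int_XE_J^2\,d\mu\le(1-c_*)^{N-\operatorname{depth}J}$, for a constant $c_*>0$.

Properties (i) and (iii) for $J=Y$ prove the proposition. At depth $N$ take $E_J=1$.

Let $J$ have children $J_j$, with relative masses $q_j\ge q$. Write $y_j=y_{J_j}$, $E_j=E_{J_j}$, and
$$z_j(x)=e^{i\omega([y_j,x]-[y_J,x])}F_{J_j}(x),\qquad S^2=\sum_jq_jE_j^2 .$$
Then $F_J=\sum q_jz_j$, so $|F_J|\le S$.

Partition $X$ into the maximal cubes $I$ with $\Delta(I,J_j)\le\delta$ for all $j$, and fix one of them. Every $E_j$ is constant on $I$. Put $D=\Delta(I,J)$. By maximality, $\Delta(I,J_j)>b\delta$ for some $j$. So (4.2) gives
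$$100\delta\le D\le1.$$
In particular $I$ is a union of cubes of $\mathcal P_J$. Each of these has $\Delta(\cdot,J)>b\delta$. By (4.1) it lies a bounded number of generations below $I$, and so has mass at least $q'\mu(I)$ for a constant $q'>0$.

Choose two points of $I$ and two points of $J$ at which $|\omega\Box|\ge D/2$. Say they lie in $I_1,I_2\in\mathcal P_J$ and in $J_1,J_2$. Moving the points of $J$ to $y_1,y_2$ changes $\omega\Box$ by at most $D/50$. Moving the other two inside $I_1,I_2$ changes it by at most $2\delta\le D/50$. Thus
$$D/3\le|\omega\Box(y_1,y_2;x,x')|\le1\qquad(x\in I_1,\ x'\in I_2).\tag{4.3}$$

We claim that $|F_J|^2\le(1-q\delta^2)S^2$ on all of $I_1$ or on all of $I_2$. Suppose this fails at $x\in I_1$ and at $x'\in I_2$. At both points,
$$\sum_jq_j|z_j-F_J|^2+\sum_jq_j(E_j^2-|z_j|^2)=S^2-|F_J|^2<q\delta^2S^2 .$$
Hence $|z_j-F_J|\le\delta S$ and $E_j\le2S$ for all $j$. By (ii) and (4.2), $|F_{J_j}(x)-F_{J_j}(x')|\le DS/25$. With $t_j=\omega\Box(y_j,y_J;x',x)$, it follows that
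$$|F_J(x')-e^{it_j}F_J(x)|\le2\delta S+DS/25\le3DS/50 .$$
Therefore $|e^{it_1}-e^{it_2}|\,|F_J(x)|\le3DS/25$. By (4.3) the left side is at least $DS/4$. This contradiction proves the claim.

Set $E_J=(1-q\delta^2)^{1/2}S$ on the cube given by the claim, and $E_J=S$ on the rest of $I$. Do this for every $I$. Then (i) holds, and (iii) holds with $c_*=qq'\delta^2$. Finally, for $x,x'$ in one cube of $\mathcal P_J$,
$$|F_J(x)-F_J(x')|\le\sum_jq_j\big(\Delta(\{x,x'\},J)+2\Delta(\{x,x'\},J_j)\big)E_j\le\tfrac{51}{50}\Delta(\{x,x'\},J)\,S.$$
This gives (ii). ∎

## 5. The Poincaré series

### A Markov chain on $\overline\Gamma$

Let $\mathrm{Sh}_R(g)$ be the closure in $\overline\Gamma$ of $\{x\in\Gamma:(e|x)_g\le R\}$. Fix $R$ so large that $\gamma x\in\mathrm{Sh}_R(\gamma)$ whenever $x\in\partial\Gamma$ and $d(\gamma^{-1},x)\ge\frac14\operatorname{diam}\partial\Gamma$. Fix $R'$ so that $\mathrm{Sh}_{R'}(g)$ is a neighbourhood of $\mathrm{Sh}_R(g)$ for all $g$. Fix an integer $M>2R'+3\delta_0+1$, where $\delta_0$ is the four-point hyperbolicity constant of $\Gamma$.

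Call a pair $(\gamma,x)\in\Gamma\times\partial\Gamma$ *separated* if $|\gamma|\ge M$ and $d(\gamma^{-1},x)\ge\frac14\operatorname{diam}\partial\Gamma$.

Let $\Gamma_0=\{x\in\Gamma:|x|<M\}$. For $M\le|g|\le2M$ choose Lipschitz functions $\chi_g\ge0$ on $\overline\Gamma$ such that:

- $\chi_g$ vanishes on $\Gamma_0$ and outside $\mathrm{Sh}_{R'}(g)$;
- $\chi_g>0$ on $\mathrm{Sh}_R(g)\setminus\Gamma_0$;
- $\sum_g\chi_g=1$ outside $\Gamma_0$.

Consider the chain that moves from $x$ to $g^{-1}x$ with probability $\chi_g(x)$ and stops on $\Gamma_0$. Put
$$w_n(\gamma,x)=\sum_{g_1\cdots g_n=\gamma}\ \prod_{j=1}^n\chi_{g_j}(g_j\cdots g_nx).$$
This is the probability that the chain started at $\gamma x$ makes $n$ first steps with product $\gamma$. In particular $0\le w_n\le1$.

**Lemma 5.1.**

- (a) *If $w_n(\gamma,x)>0$, then $n\le|\gamma|\le2Mn$ and $(\gamma^{-1}|x)\le C$.*
- (b) *The functions $w_n(\gamma,\cdot)$ are Lipschitz, uniformly in $n$ and $\gamma$.*
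- (c) *If $(\gamma,x)$ is separated, then $w_n(\gamma,x)>0$ for some $n$.*

*Proof.* Write $p=\gamma x$ and $\gamma_j=g_1\cdots g_j$.

(a) By continuity we may take $x\in\Gamma$. Along a path of positive probability, $(\gamma_{j-1}|p)_{\gamma_j}\le R'$. So $|\gamma_j^{-1}p|$ decreases by at least $M-2R'\ge1$ at each step, whence $|\gamma|\ge n$.

We show by induction that $(e|p)_{\gamma_j}\le R'+\delta_0$. We have $(\gamma_j|p)_{\gamma_{j-1}}\ge M-R'$. The four-point inequality and the inductive hypothesis give $(e|\gamma_j)_{\gamma_{j-1}}\le R'+2\delta_0$. Hence $(e|\gamma_{j-1})_{\gamma_j}\ge M-R'-2\delta_0$. A second application gives $(e|p)_{\gamma_j}\le R'+\delta_0$. Finally, $(e|p)_\gamma=(\gamma^{-1}|x)$.

(b) We may assume that $d(x,x')$ is small. Changing one factor at a time bounds $|w_n(\gamma,x)-w_n(\gamma,x')|$ by
$$\sum_{j=1}^n\ \sum_{\gamma'g\gamma''=\gamma}w_{j-1}(\gamma',\gamma'^{-1}p)\,\big|\chi_g(g\gamma''x)-\chi_g(g\gamma''x')\big|\,w_{n-j}(\gamma'',x').$$
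When the last factor is non-zero, (a) and (2.1) bound the middle one by $Ce^{-\kappa(n-j)}d(x,x')$. The first factors are probabilities of disjoint events, so their sum over $\gamma'$ is at most $1$. Summing over $g$ and $j$ gives (b).

(c) Cut a geodesic from $e$ to $\gamma$ into pieces $g_j$ of length between $M$ and $2M$. For $p'\in\Gamma$, the triangle inequality gives $(\gamma_{j-1}|p')_{\gamma_j}\le(e|p')_\gamma$. Passing to closures, $\gamma_{j-1}^{-1}p\in\mathrm{Sh}_R(g_j)$ for all $j$. ∎

### The transfer operator

From now on $\nu>0$ is any sufficiently small Hölder exponent, and constants may depend on it. Write $[f]_\nu$ for the Hölder seminorm. For $z\in\mathfrak a^*\otimes\mathbb C$ define an operator on $C^\nu(\overline\Gamma)$ by
$$L_zf(x)=\sum_g\chi_g(gx)e^{-z\beta(g,x)}f(gx).$$
It depends holomorphically on $z$, and
$$L_z^nf(x)=\sum_\gamma w_n(\gamma,x)e^{-z(a(\gamma)+[\gamma^{-1},x])}f(\gamma x),\qquad\int L_\varphi f\,d\mu=\int f\,d\mu .$$

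Write $\omega=\operatorname{Im}z$ and suppose $|\operatorname{Re}z-\varphi|\le\varepsilon\le1$. Put $K_n=Cne^{C\varepsilon n}$. Lemmas 2.2, 2.5 and 5.1, together with (2.1), give for $n\ge1$
$$\|L_z^nf\|_\infty\le K_n\|f\|_\infty,\qquad[L_z^nf]_\nu\le K_n\big((1+|\omega|)\|f\|_\infty+e^{-\kappa\nu n}[f]_\nu\big).\tag{5.1}$$

**Proposition 5.2.** *There are $\varepsilon,A,\omega_0>0$ such that, for $|\operatorname{Re}z-\varphi|\le\varepsilon$ and $|\omega|\ge\omega_0$, the operator $1-L_z$ is invertible and $\|(1-L_z)^{-1}\|\le|\omega|^A$.*

*Proof.* Put $\|f\|_\omega=\|f\|_\infty+[f]_\nu/|\omega|$ and assume $\|f\|_\omega\le1$. Let $n$ be the least integer with $e^{-\kappa\nu n}\le|\omega|^{-2}$. For $x\in\overline\Gamma$,
$$L_z^{2n}f(x)=\sum_{\gamma,g}w_n(\gamma,gx)\,w_n(g,x)\,e^{-z(a(\gamma)+[\gamma^{-1},gx]+\beta(g,x))}f(\gamma gx).$$

Let $r$ be a small negative power of $|\omega|$, to be chosen. Since $\Gamma$ grows at most exponentially, $\overline\Gamma$ splits into $O(r^{-A_1})$ sets $T$ of diameter at most $r$, for some constant $A_1$. Mark a point $p_T$ in each. We make three replacements:

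1. Replace $f(\gamma gx)$ by $f(\gamma)$.
2. When $gx\in T$, replace $w_n(\gamma,gx)e^{-\operatorname{Re}z[\gamma^{-1},gx]}$ by its value with $p_T$ in place of $gx$.
3. Replace $e^{-i\omega[\gamma^{-1},gx]}$ by the mean of $e^{-i\omega[\cdot,\cdot]}$ over $O_{\gamma^{-1}}\times O_g$, for $\overline\mu\otimes\mu$.

By (2.1) and Lemma 5.1, the total error is $O(K_n^2(|\omega|^{-1}+r^\nu))$.

After these replacements, the coefficient of the mean in the terms belonging to one $T$ is a product $b_T(\gamma)b_T'(g)$. Both factors are supported on lengths between $n$ and $2Mn$, and
$$|b_T(\gamma)|\le Ce^{C\varepsilon n}\,\overline\mu(O_{\gamma^{-1}}),\qquad|b_T'(g)|\le Ce^{C\varepsilon n}\mu(O_g).$$
The sets $O_g$ that occur are close to $p_T$. By Lemma 5.1(a), the sets $O_{\gamma^{-1}}$ that occur stay at a fixed distance from $p_T$. Both families have multiplicity $O(n)$.

So the terms belonging to $T$ add up to an integral as in Proposition 4.1, with both functions bounded by $K_n$. Hence
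$$\|L_z^{2n}f\|_\infty\le CK_n^2\big(|\omega|^{-1}+r^\nu+r^{-A_1}|\omega|^{-\varepsilon_1}\big)\le CK_n^2|\omega|^{-\varepsilon_2}$$
for a suitable $r$. Here $\varepsilon_2\in(0,1)$ does not depend on $\varepsilon$.

Applying (5.1) once more gives $\|L_z^{3n}f\|_\omega\le CK_n^3|\omega|^{-\varepsilon_2}$. Since $n=O(\log|\omega|)$, this is at most $1/2$ when $\varepsilon$ is small and $|\omega|$ is large. Conclude with (5.1) and the identity $(1-L_z)^{-1}=(1-L_z^{3n})^{-1}\sum_{j<3n}L_z^j$. ∎

**Lemma 5.3.** *Let $u:\partial\Gamma\to\mathbb R/2\pi\mathbb Z$ be continuous. If $\omega\beta(\gamma,x)=u(\gamma x)-u(x)$ modulo $2\pi$ for all separated pairs, then $\omega=0$.*

*Proof.* Let $X,Y$ be small neighbourhoods of two points realizing the diameter of $\partial\Gamma$. Take $x,x'\in X$ and $\gamma_n^{-1}\to y\in Y$. By (2.1), $d(\gamma_nx,\gamma_nx')\to0$. So $\omega([y,x]-[y,x'])=u(x')-u(x)$ modulo $2\pi$. Thus $\omega\Box\in2\pi\mathbb Z$ on $Y^2\times X^2$. Shrinking $X$ and $Y$ gives $\Delta_\omega(X,Y)=0$, and Lemma 3.2 applies. ∎

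**Proposition 5.4.** *For $\omega\ne0$ the operator $1-L_{\varphi+i\omega}$ is invertible. The number $1$ is an isolated, algebraically simple eigenvalue of $L_\varphi$. Its projector is $f\mapsto\psi\int f\,d\mu$, with $\psi>0$ on $\partial\Gamma$.*

*Proof.* By (5.1) with $\varepsilon=0$ and Hennion's theorem [Hen], the essential spectral radius of $L_{\varphi+i\omega}$ is at most $e^{-\kappa\nu}$. So it suffices to study solutions $f\ne0$ of $L_{\varphi+i\omega}f=f$.

Such an $f$ does not vanish identically on $\partial\Gamma$. Otherwise $f(\gamma x)=O(e^{-\kappa\nu n})$ in each term of $L^n_{\varphi+i\omega}f(x)$, and $f=0$.

We have $|f|\le L_\varphi^n|f|$, and both sides have the same integral. So they agree on $\partial\Gamma$. By Lemma 5.1(c), for every separated pair,
$$f(\gamma x)\neq0\ \Longrightarrow\ f(x)\ne0\ \text{ and }\ e^{-i\omega\beta(\gamma,x)}f(\gamma x)/f(x)>0 .$$
For fixed $x$, the points $\gamma x$ with $(\gamma,x)$ separated are dense in $\partial\Gamma$. Hence $f$ vanishes nowhere on $\partial\Gamma$, and the eigenspace has dimension at most one. Lemma 5.3 applied to $\arg f$ gives $\omega=0$. Then $\arg f$ is constant on $\partial\Gamma$.

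Since $L_\varphi^*\mu=\mu$, the number $1$ is an eigenvalue of $L_\varphi$. Its eigenfunction has non-zero integral, so there is no Jordan block. ∎

For $z$ near $\varphi$, let $\Lambda(z)$ be the analytic continuation of this eigenvalue. Define $\mathsf v\in\mathfrak a$ by $d\Lambda_\varphi(\zeta)=-\zeta(\mathsf v)$, and put $\mathfrak w=\{\zeta\in\mathfrak a^*:\zeta(\mathsf v)=0\}$.

**Lemma 5.5.** *We have $\varphi(\mathsf v)>0$. For small $\zeta\in\mathfrak w$, the equation $\Lambda(s\varphi+i\zeta)=1$ has a unique solution $s(\zeta)$ near $1$. It is analytic, and*
$$s(\zeta)=1-Q(\zeta)+O(|\zeta|^3)$$
*with $Q$ a positive definite quadratic form.*

*Proof.* On $\partial\Gamma$, the numbers $q_g(x)=\chi_g(gx)e^{-\varphi\beta(g,x)}\psi(gx)/\psi(x)$ are transition probabilities from $x$ to $gx$. The measure $\psi\mu$ is stationary for them. Differentiating $\Lambda^n$ shows that $n\mathsf v$ is the mean of $\beta(\gamma,x)$ over $n$ steps. So $n\varphi(\mathsf v)\ge cn-C$ for all $n$, and $\varphi(\mathsf v)>0$.

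Let $\zeta\in\mathfrak w$. On $\partial\Gamma$, write the eigenfunction of $L_{\varphi+t\zeta}$ as $\psi e^{-tu_t}$, with $u_t$ real and analytic in $t$. Then
$$\Lambda(\varphi+t\zeta)=\sum_gq_g(x)\,e^{-t(\zeta\beta(g,x)+u_t(gx)-u_t(x))}.$$
Differentiate twice at $t=0$ and integrate against $\psi\mu$. The terms involving $\partial_tu_t$ cancel by stationarity, leaving
$$d^2\Lambda_\varphi(\zeta,\zeta)=\int\sum_gq_g(x)\big(\zeta\beta(g,x)+u_0(gx)-u_0(x)\big)^2\psi(x)\,d\mu(x).$$
If this vanishes, Lemmas 5.1(c) and 5.3 give $\zeta=0$. The implicit function theorem now gives $s(\zeta)$, with $Q(\zeta)=d^2\Lambda_\varphi(\zeta,\zeta)/2\varphi(\mathsf v)$. ∎

### The counting formula

Let $\mathcal H=C^{2\nu}(\overline\Gamma\times\overline\Gamma)$ and $z_\zeta=s(\zeta)\varphi+i\zeta$. For a smooth compactly supported $f:\mathfrak a\to\mathcal H$, put $\widehat f(z)=\int e^{z(v)}f(v)\,dv$.

Below, $d\zeta$ is a suitably normalized Lebesgue measure on $\mathfrak w$. When $k=1$ we identify $\mathfrak a$ with $\mathbb R$ by $\varphi$, and integration in $\zeta$ means evaluation at $0$.

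**Theorem 5.6.** *There are $r_0,\varepsilon,A>0$ and an analytic family $\mathcal R_\zeta\in\mathcal H^*$, for $|\zeta|\le r_0$, such that*
$$\sum_\gamma f(a(\gamma))(\gamma)=\int_{|\zeta|\le r_0}\mathcal R_\zeta\big(\widehat f(z_\zeta)\big)\,d\zeta+O\Big(\sum_{|I|\le A}\int\big(1+e^{(1-\varepsilon)\varphi(v)}\big)\|\partial^If(v)\|\,dv\Big).$$
*We have $\frac12\le\operatorname{Re}s(\zeta)\le1-c|\zeta|^2$ for $|\zeta|\le r_0$. The number $\mathcal R_\zeta(F)$ depends only on the restriction of $F$ to $\partial\Gamma\times\partial\Gamma$, and*
$$\mathcal R_0(F)=c_\varphi\int F\,d\overline\mu\,d\mu,\qquad c_\varphi>0.$$

*Proof.* Consider the series $\mathcal E(F,z)=\sum_\gamma F(\gamma)e^{-z(a(\gamma))}$. For $b\in\Gamma$ put
$$F_b(x)=F(b^{-1},x)-\sum_g\chi_g(b)F(b^{-1}g,x).$$
Since $d(b^{-1},b^{-1}g)\le Ce^{-\kappa|b|}$, we have $\|F_b\|_{C^\nu}\le Ce^{-\kappa\nu|b|}\|F\|_{\mathcal H}$.

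The chain $(b_n)$ started at $b_0=x\in\Gamma$ decreases word length, so it stops after finitely many steps. Telescope $F(b_n^{-1},x)$ along it and take expectations. This gives
$$F(x^{-1},x)=\sum_{n\ge0}\ \sum_{\gamma b=x}w_n(\gamma,b)F_b(x).$$
Multiply by $e^{-z(a(x))}$, use $a(\gamma b)=a(b)+\beta(\gamma,b)$, and sum over $x$. For $\operatorname{Re}z=s\varphi$ with $s>1$ everything converges absolutely, and we get
$$\mathcal E(F,z)=\sum_{b\in\Gamma}e^{-z(a(b))}\big((1-L_z)^{-1}F_b\big)(b).\tag{5.2}$$
By Lemma 2.5, the right side converges whenever $\operatorname{Re}z$ is close to $\varphi$ and $1-L_z$ is invertible.

Write $z=s\varphi+i\zeta$ with $s\in\mathbb C$ and $\zeta\in\mathfrak w$. Propositions 5.2 and 5.4, Lemma 5.5 and compactness give small constants $r_0>0$ and $\varepsilon_0>\varepsilon>0$ with the following properties.

- For $|\zeta|\le r_0$, the only possible singularity of $s\mapsto\mathcal E(F,z)$ in the strip $|\operatorname{Re}s-1|\le\varepsilon_0$ is a simple pole at $s(\zeta)$, and $|s(\zeta)-1|<\varepsilon_0/2$.
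- For $|\zeta|>r_0$, there is no singularity in the strip $|\operatorname{Re}s-1|\le\varepsilon$.
- Away from the poles, $|\mathcal E(F,z)|\le C(1+|z|)^C\|F\|$ on these strips.

Let $\mathcal R_\zeta(F)$ be the residue at $s(\zeta)$. Fourier inversion gives
$$\sum_\gamma f(a(\gamma))(\gamma)=(2\pi)^{-k}\int_{\operatorname{Re}z=(1+\varepsilon)\varphi}\mathcal E\big(\widehat f(z),z\big)\,d\operatorname{Im}z .$$
For each $\zeta$, move the $s$-contour to $\operatorname{Re}s=1-\varepsilon_0$ if $|\zeta|\le r_0$, and to $\operatorname{Re}s=1-\varepsilon$ otherwise. The residues give the main term. Integration by parts in $\widehat f$ bounds the remaining integrals as stated.

If $F$ vanishes on $\partial\Gamma\times\partial\Gamma$, then $F(\gamma)=O(e^{-c|\gamma|})$. The series then converges near $s(\zeta)$, provided $\varepsilon_0$ was chosen small. So $\mathcal R_\zeta(F)=0$.

By (5.2) and Proposition 5.4,
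$$\mathcal R_0(F)=\varphi(\mathsf v)^{-1}\sum_be^{-\ell(b)}\psi(b)\int F_b\,d\mu .$$
Thus $\mathcal R_0(F)$ is unchanged when $F$ is replaced by its $\mu$-average in the second variable. By symmetry it is also unchanged by $\overline\mu$-averaging in the first variable. Hence $\mathcal R_0(F)=\mathcal R_0(1)\int F\,d\overline\mu\,d\mu$. Finally $\mathcal R_0(1)=\lim_{s\downarrow1}(s-1)\sum e^{-s\ell(\gamma)}$, which is positive by Lemma 2.5. ∎

**Corollary 5.7.** *Fix $U:\overline\Gamma\times\overline\Gamma\to\mathfrak a$ with components in $\mathcal H$. There is $\varepsilon>0$ such that, for $F\in\mathcal H$, for $T,t\ge1$, and for every convex set $B\subset\{|v|\le T,\ \varphi(v)\le t\}$,*
$$\sum_{a(\gamma)+U(\gamma)\in B}F(\gamma)=\int_B\int_{|\zeta|\le r_0}\mathcal R_\zeta\big(Fe^{-z_\zeta(U)}\big)e^{z_\zeta(v)}\,d\zeta\,dv+O\big(\|F\|\,T^ke^{(1-\varepsilon)t}\big).$$

*Proof.* By linearity we may assume $F\ge0$. For $\tau\in(0,1)$, choose smooth functions $0\le f_-\le1_B\le f_+\le1$ which agree with $1_B$ outside the $\tau$-neighbourhood of $\partial B$, and whose derivatives of order $j$ are $O(\tau^{-j})$. By convexity, that neighbourhood has volume $O(\tau T^{k-1})$.

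Apply Theorem 5.6 to $v\mapsto f_\pm(v+U)F$, whose transform is $\widehat f_\pm(z)Fe^{-z(U)}$. The inner integral in the statement is $O(\|F\|(1+e^{\varphi(v)}))$. So the total error is at most
$$C\|F\|T^k\big(\tau e^t+\tau^{-A}e^{(1-\varepsilon)t}\big).$$
Take $\tau=e^{-\varepsilon t/(A+1)}$. ∎

For $k=1$ this reads
$$\sum_{a(\gamma)+U(\gamma)\le t}F(\gamma)=c_\varphi e^t\int Fe^{-U}d\overline\mu\,d\mu+O\big(\|F\|e^{(1-\varepsilon)t}\big).\tag{5.3}$$

## 6. Theorems A and B

### Counting norms and Cartan projections

*Proof of Theorem A.* Let $\|\cdot\|_2$ be the Euclidean operator norm. Since the determinant is $\pm1$, we have $\sigma_1^d\ge(\sigma_1/\sigma_2)^{d-1}$. So $\log\|\rho\gamma\|_2\ge c|\gamma|-C$. Let $h$ be its critical exponent and take $a(\gamma)=h\log\|\rho\gamma\|_2$. This is non-degenerate by Example 2.3.

By (2.4) and Remark 2.1, $h\log\|\rho\gamma\|=a(\gamma)+U(\gamma)$ for a Hölder function $U$. Its boundary values are $U(y,x)=h\log\|v\otimes\theta\|$, for Euclidean unit vectors $v\in\xi(x)$ and $\theta\in\eta(y)$.

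Now (5.3) gives the theorem, with $m_0$ proportional to $e^{-U}\overline\mu\otimes\mu$. For an operator norm, $\|v\otimes\theta\|=\|v\|\,\|\theta\|$, so $m_0$ is a product. The statement about fixed points follows from (2.3) and Remark 2.1. ∎

Item 1 of Theorem B is (5.3) with $F=1$ and $U=0$, by Examples 2.3 and 2.4.

### Mixing

Assume that $\Gamma$ is torsion free. Let $\partial^2\Gamma$ be the set of pairs of distinct boundary points. The group acts on $\partial^2\Gamma\times\mathfrak a$ by
$$g(y,x,v)=(gy,gx,v+\beta(g,x)).$$
By (2.5) it preserves the *Bowen–Margulis measure* $m=e^{-\varphi[y,x]}\,d\overline\mu(y)\,d\mu(x)\,dv$.

Suppose that $(y,x)$ and $\gamma^{-1}(y,x)$ lie in a fixed compact subset of $\partial^2\Gamma$. Then $e$ and $\gamma$ are at bounded distance from a geodesic joining $y$ to $x$. By Lemma 2.2,
$$\beta(\gamma,\gamma^{-1}x)=\begin{cases}a(\gamma)+O(1)&\text{if $\gamma$ is on the side of $x$,}\\-a(\gamma^{-1})+O(1)&\text{if $\gamma$ is on the side of $y$.}\end{cases}\tag{6.1}$$
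Since $\varphi$ is positive, the action is proper. It is cocompact when $k=1$. Let $\Omega$ be the quotient.

Put $\mathsf u=\mathsf v/\varphi(\mathsf v)$, and let $\psi_t$ be translation by $t\mathsf u$ on $\Omega$. For $k=1$ this is the *translation flow*. A compactly supported Hölder function on $\Omega$ has the form $\widetilde\Phi=\sum_g\Phi\circ g$, with $\Phi$ Hölder and compactly supported.

**Proposition 6.1.** *For two such functions there are $\varepsilon>0$ and an analytic function $B$, with $B(0)=c_\varphi\, m(\Phi_1)m(\Phi_2)$, such that*
$$\int_\Omega\widetilde\Phi_1\cdot(\widetilde\Phi_2\circ\psi_t)\,dm=\int_{|\zeta|\le r_0}B(\zeta)e^{(s(\zeta)-1)t}d\zeta+O(e^{-\varepsilon t}).$$
*The number $\varepsilon$ depends on the functions only through their Hölder exponent.*

*Proof.* We run Roblin's unfolding argument [Ro] in reverse. Extend the $\Phi_i$ to Hölder functions on $\overline\Gamma^2\times\mathfrak a$, with compact support disjoint from the diagonal of $\partial\Gamma$. Unfold the integral and substitute $x=\gamma x'$. The correlation becomes
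$$\sum_\gamma e^{-\ell(\gamma)}\iiint\Phi_1(y,\gamma x',v)\,\Phi_2\big(\gamma^{-1}y,x',v+t\mathsf u-a(\gamma)-[\gamma^{-1},x']\big)\,e^{-\varphi([y,\gamma x']+[\gamma^{-1},x'])}\,d\overline\mu(y)\,d\mu(x')\,dv .$$

Replace $\gamma x'$ by $\gamma$ and $\gamma^{-1}y$ by $\gamma^{-1}$. For large $t$, a non-zero integrand forces $(y|\gamma)$ and $(\gamma^{-1}|x')$ to be bounded, and $\ell(\gamma)=t+O(1)$. Before the replacement this follows from (6.1), and afterwards from the supports. So by (2.1) and Lemma 2.5 the error is $O(e^{-ct})$.

What remains is $\sum_\gamma e^{-\ell(\gamma)}H(t\mathsf u-a(\gamma))(\gamma)$, where
$$H(w)(p,q)=\iiint\Phi_1(y,q,v)\,\Phi_2(p,x,v+w-[p,x])\,e^{-\varphi([y,q]+[p,x])}\,d\overline\mu(y)\,d\mu(x)\,dv .$$
For small $\nu$, the map $H:\mathfrak a\to\mathcal H$ is Hölder and compactly supported.

Mollify $H$ at scale $e^{-\varepsilon't}$ with $\varepsilon'$ small, and apply Theorem 5.6 to $v\mapsto e^{-\varphi(v)}H(t\mathsf u-v)$. The errors from mollifying and from Theorem 5.6 are both exponentially small. Since $(z_\zeta-\varphi)(\mathsf u)=s(\zeta)-1$, we obtain the formula with
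$$B(\zeta)=\mathcal R_\zeta\Big(\int e^{(\varphi-z_\zeta)(w)}H(w)\,dw\Big).$$
Fubini's theorem gives the value of $B(0)$. ∎

Take $k=1$. Choosing $\widetilde\Phi_1=\widetilde\Phi_2=1$ gives
$$c_\varphi\,m(\Omega)=1.\tag{6.2}$$
The proposition is then item 3 of Theorem B. For general $k$, Lemma 5.5 and Laplace's method give the following. By Example 2.4 it applies to every Zariski dense $\Theta$-Anosov representation of $\Gamma$.

**Corollary 6.2.** *The correlation in Proposition 6.1 has an asymptotic expansion $t^{-(k-1)/2}\sum_{j\ge0}b_jt^{-j}$. Here $b_0=c\,m(\Phi_1)m(\Phi_2)$, with $c>0$ independent of the functions.*

### Counting periods

*Proof of item 2 of Theorem B.* Take $k=1$, normalized as above. Choose $\Phi\ge0$ Hölder and compactly supported with $\widetilde\Phi=1$, and put $\Psi(y,x)=\int\Phi(y,x,v)\,dv$.

Let $\gamma$ be a positive power of the primitive element $\gamma_0$. Its centralizer is $\langle\gamma_0\rangle$, and $\gamma_0$ translates the line $(\gamma_-,\gamma_+)\times\mathbb R$ by $\lambda(\gamma_0)$. Therefore
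$$\sum_{\gamma'\in[\gamma]}\Psi(\gamma'_-,\gamma'_+)=\lambda(\gamma_0).$$

We have $\lambda(\gamma)=a(\gamma)+[\gamma^{-1},\gamma_+]$. By (2.3) and Remark 2.1, there is a Hölder function $U$, equal to $[\cdot,\cdot]$ on the support of $\Psi$, such that $\lambda(\gamma)=a(\gamma)+U(\gamma)$ whenever $\Psi(\gamma_-,\gamma_+)\ne0$. In the same way, $\Psi(\gamma_-,\gamma_+)=F(\gamma)$ for a Hölder function $F$ with boundary values $\Psi$. So (5.3) and (6.2) give
$$\sum_{[\gamma]\neq[e]:\ \lambda(\gamma)\le t}\lambda(\gamma_0)=c_\varphi m(\Omega)e^t+O(e^{(1-\varepsilon)t})=e^t+O(e^{(1-\varepsilon)t}).$$
The non-primitive classes contribute $O(te^{t/2})$. Partial summation gives the result. ∎

## 7. Riemannian balls: Theorem C

Let $\rho$ be Borel Anosov and Zariski dense. Let $\mathfrak a$ be the Cartan subspace and $a(\gamma)=a(\rho\gamma)$, which is non-degenerate by Example 2.4. Identify $\mathfrak a$ with $\mathfrak a^*$ using the inner product for which $d_X(o,go)=|a(g)|$.

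Let $h$ be the exponential growth rate of $N_o$. By a theorem of Quint [Q], also used in the last section of [S1], there is a positive form $\varphi$ of critical exponent $1$ with $|\varphi|=h$. We apply §5 to this form.

**Lemma 7.1.** *The space $\mathfrak w$ is the orthogonal complement of $\varphi$.*

*Proof.* A real form $\varphi'$ near $\varphi$ is positive, with critical exponent $h'$ near $1$. By Landau's theorem, $\mathcal E(1,s\varphi')$ is singular at $s=h'$. So (5.2) gives $\Lambda(h'\varphi')=1$.

Near $\varphi$, the hypersurface $\{\Lambda=1\}$ meets each ray once. It therefore consists of forms of critical exponent $1$. Such a form $\varphi'$ has norm at least $h$, because $\varphi'(a(\gamma))\le|\varphi'||a(\gamma)|$. So $\varphi$ minimizes the norm on this hypersurface, whose tangent space at $\varphi$ is $\mathfrak w$. ∎

### The expansion

Let $p=go$. Then $d_X(p,\rho(\gamma)o)=|a(\gamma)+U_p(\gamma)|$, where
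$$\chi_\alpha(U_p(y,x))=\log\|\pi_\alpha(g^{-1})P_\alpha(x)\|$$
and $P_\alpha$ is the map from the proof of Lemma 2.2 for $\pi_\alpha\rho$. So $U_p$ is Hölder. On the boundary it is the Iwasawa cocycle $\sigma(g^{-1},\cdot)$, evaluated at the limit flag of $x$.

Put $A(p,\zeta)=\mathcal R_\zeta(e^{-z_\zeta(U_p)})$. This function is analytic in $(p,\zeta)$, and $A(p,0)>0$.

Apply Corollary 5.7 to the ball of radius $t$. Write $v=\tau\varphi/h+tw$ with $w\in\mathfrak w$, and integrate in $\tau$. The lower endpoint contributes $O(t^{k-1})$, so
$$N_p(t)=t^{k-1}\int_{|w|\le1}\int_{|\zeta|\le r_0}\frac{A(p,\zeta)}{h\,s(\zeta)}\,e^{tS(\zeta,w)}\,d\zeta\,dw+O(e^{(h-\varepsilon)t}),$$
where
$$S(\zeta,w)=h\,s(\zeta)\sqrt{1-|w|^2}+i\langle\zeta,w\rangle .$$
For $k=1$ this already proves the theorem, so assume $k\ge2$. We have $\operatorname{Re}S\le h-c(|\zeta|^2+|w|^2)$. The origin is a critical point, with
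$$-S''(0)=\begin{pmatrix}2hQ&-iI\\-iI&hI\end{pmatrix}.$$

The stationary phase theorem for complex phases [Hö, Theorem 7.7.5] says that, for a smooth amplitude $u$ supported near the origin,
$$\int e^{tS}u\ \sim\ e^{ht}\det\big(-tS''(0)/2\pi\big)^{-1/2}\sum_{j\ge0}t^{-j}(D_ju)(0).$$
Here $D_0=1$, the operator $D_j$ has order $2j$, and the second order part of $D_1$ is $\frac12\langle(-S''(0))^{-1}\partial,\partial\rangle$.

Our integral has dimension $2(k-1)$, so the determinant cancels the factor $t^{k-1}$. This gives the expansion in Theorem C, with
$$c_j(p)=\big(\mathcal D_jA(p,\cdot)\big)(0).$$
The $\mathcal D_j$ are differential operators in $\zeta$ that do not depend on $p$, and $\mathcal D_0$ is a positive constant. The second order part of $\mathcal D_1$ is a positive multiple of $\langle\mathsf M\partial,\partial\rangle$, where $\mathsf M$ is the upper left block of $(-S''(0))^{-1}$. By the Schur complement formula,
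$$\mathsf M=(2hQ+h^{-1}I)^{-1},$$
which is positive definite.

### The second term does not vanish

Let $\varrho$ be the half sum of the positive roots, with multiplicities. For every Weyl invariant polynomial $P$, there is an invariant differential operator on $X$ for which each function $go\mapsto e^{-z(\sigma(g^{-1},x))}$ is an eigenfunction, with eigenvalue $P(z-\varrho)$ [Hel, Chapter II, §5].

The functional $\mathcal R_\zeta$ is continuous and depends only on boundary values. So $A(\cdot,\zeta)$ is an eigenfunction of this operator, with eigenvalue $P(z_\zeta-\varrho)$.

Suppose that $c_1\equiv0$. Applying these operators to $c_1$ gives
$$\mathcal D_1\big[P(z_\zeta-\varrho)A(p,\zeta)\big]_{\zeta=0}=0\qquad\text{for all invariant }P.\tag{7.1}$$
We will find $P$ such that
$$P(z_\zeta-\varrho)=-q(\zeta)+O(|\zeta|^3),$$
with $q$ a non-zero positive semi-definite quadratic form. The left side of (7.1) is then a non-zero multiple of $\operatorname{tr}(\mathsf Mq)\,A(p,0)$. This does not vanish, which is a contradiction. Recall that $z_\zeta=\varphi+i\zeta+O(|\zeta|^2)$.

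If $\varphi=\varrho$, take $P(z)=\langle z,z\rangle$. Then $q(\zeta)=|\zeta|^2$.

If $\varphi\ne\varrho$, it suffices to find a real invariant polynomial $P_1$ whose differential at $\varphi-\varrho$ is non-zero on $\mathfrak w$. Indeed, $P=(P_1-P_1(\varphi-\varrho))^2$ then works, with $q(\zeta)=dP_1(\zeta)^2$. There are two cases.

- If $\varrho$ is not proportional to $\varphi$, take $P_1(z)=\langle z,z\rangle$. By Lemma 7.1 its differential on $\mathfrak w$ is $-2\langle\varrho,\cdot\rangle$, which is non-zero.
- Otherwise $\varphi-\varrho$ is a non-zero multiple of $\varrho$, so its Weyl orbit is free. Interpolating along this orbit and averaging produces an invariant polynomial with any prescribed differential at $\varphi-\varrho$. Since $k\ge2$, we have $\mathfrak w\ne0$, and $P_1$ exists.

So $c_1$ is a non-zero real analytic function, and its zero set has measure zero. This completes the proof of Theorem C. ∎

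## References

[BLT] A. Backus, J. Leng, Z. Tao, *The fractal uncertainty principle via Dolgopyat's method in higher dimensions*, arXiv:2302.11708.

[Be] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).

[BPS] J. Bochi, R. Potrie, A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019).

[CS] M. Chow, P. Sarkar, *Exponential prime orbit theorems for Anosov subgroups*, arXiv:2408.11274.

[DMS] B. Delarue, D. Monclair, A. Sanders, *Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing*, arXiv:2403.14257.

[Do] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).

[DJ] S. Dyatlov, L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, Anal. PDE 11 (2018).

[DZ] S. Dyatlov, M. Zworski, *Fractal uncertainty for transfer operators*, arXiv:1710.05430.

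[ELO] S. Edwards, M. Lee, H. Oh, *Local limit theorems and counting for transverse subgroups*, arXiv:2611.20668.

[GH] É. Ghys, P. de la Harpe, *Sur les groupes hyperboliques d'après Mikhael Gromov*, Birkhäuser, 1990.

[GLW] Y. Guedes Bonthonneau, T. Lefeuvre, T. Weich, *The spectrum of Anosov representations*, arXiv:2603.24519.

[GGKW] F. Guéritaud, O. Guichard, F. Kassel, A. Wienhard, *Anosov representations and proper actions*, Geom. Topol. 21 (2017).

[GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).

[Hel] S. Helgason, *Groups and geometric analysis*, Academic Press, 1984.

[Hen] H. Hennion, *Sur un théorème spectral et son application aux noyaux lipchitziens*, Proc. Amer. Math. Soc. 118 (1993).

[Hö] L. Hörmander, *The analysis of linear partial differential operators I*, Springer, 1983.

[KRS] A. Käenmäki, T. Rajala, V. Suomala, *Existence of doubling measures via generalised nested cubes*, Proc. Amer. Math. Soc. 140 (2012).

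[Li] J. Li, *Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

[PS] M. Pollicott, R. Sharp, *Zeta functions in higher Teichmüller theory*, Math. Z. 306 (2024).

[Q] J.-F. Quint, *Divergence exponentielle des sous-groupes discrets en rang supérieur*, Comment. Math. Helv. 77 (2002).

[Ro] T. Roblin, *Ergodicité et équidistribution en courbure négative*, Mém. Soc. Math. Fr. 95 (2003).

[S1] A. Sambarino, *Quantitative properties of convex representations*, Comment. Math. Helv. 89 (2014).

[S2] A. Sambarino, *The orbital counting problem for hyperconvex representations*, Ann. Inst. Fourier 65 (2015).

[Ti] J. Tits, *Représentations linéaires irréductibles d'un groupe réductif sur un corps quelconque*, J. Reine Angew. Math. 247 (1971).
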